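# The cubic law for near-optimal tours and matchings in the mean-field model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous and Percus conjectured that, in the mean-field travelling salesman and minimum matching problems, changing a proportion δ of the edges of the optimum raises its length by a proportion of order δ³. We prove this in every pseudo-dimension d ≥ 1. We also prove that the limiting cost curve exists, and we determine the constant in front of δ³.

## 1. Introduction

Fix a real d ≥ 1. Give the edges of a graph the lengths ℓ(e) = (nω_e)^{1/d}, where the ω_e are independent Exp(1) variables. We consider three problems:

- minimum perfect matching in K_n, with n even;
- minimum perfect matching in K_{n,n}, the assignment problem;
- the travelling salesman problem (TSP) in K_n.

Put b = 1 for the first two and b = 2 for the TSP. If the graph has N vertices, every feasible solution has bN/2 edges. Let F* be the optimum and define

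$$\varepsilon_n(\delta)=\min\Big\{\frac{\ell(F)-\ell(F^*)}{|F^*|}:\ F\text{ feasible},\ |F\setminus F^*|\ge\delta|F^*|\Big\}.$$

### Previous results

Aldous and Percus [4] conjectured that ε_n(δ) converges to a function ε(δ) of order δ³. Their evidence was a numerical solution of cavity equations; see also [2]. Pagnani, Parisi and Ratiéville [10] found the same exponent for matching, also non-rigorously.

The limiting optimal costs are known, by work of Aldous [1] and Wästlund [13, 14]. The unperturbed cavity equations have been studied in [1, 5, 8, 9, 11, 12]. For near-optimal solutions, the rigorous results are qualitative. Aldous [1] proved *asymptotic essential uniqueness* for the assignment problem with d = 1: the cost of a change of fixed size δ > 0 stays bounded away from zero. Chatterjee and Ray [6] study a related qualitative notion of stability. To my knowledge, neither an upper nor a lower bound of order δ³ was known for any of the three problems.

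For minimal spanning trees, Aldous, Bordenave and Lelarge [3] proved that the exponent is 2.

### The result

Let (ξ_i) be a Poisson process with intensity ρ(t) = d t^{d−1}1_{t>0}. Write min^{(b)} for the b-th smallest value. The cavity equation of Mézard–Parisi and Krauth–Mézard is

$$X\overset{d}{=}{\min_i}^{(b)}(\xi_i-X_i),\tag{1}$$

where the X_i are independent copies of X. We fix the solution constructed in Section 2 and put

$$G(y)=\mathbb E(y+X)_+^d,\qquad g(y)=\mathbb E\rho(y+X),\qquad \varphi_j(y)=\mathbb P\big(\mathrm{Poi}(G(y))=j-1\big),$$

$$\alpha=\int_{\mathbb R} g^2\varphi_b,\qquad \beta=\int_{\mathbb R} g^3(\varphi_b+\varphi_{b-1}).$$

In Section 5 we show that the system

$$H'=-uH,\qquad J'=J/u,\qquad u'=1+u^2-u(H+J)\tag{2}$$

has exactly one positive solution on [0,∞) with u(0) = 1, H(0) = J(0) and J(w)/w → 1 as w → ∞. Put κ = 2∫₀^∞ HJ. This constant depends on neither b nor d.

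**Theorem 1.** *For each of the three problems, every d ≥ 1 and every δ ∈ [0,1), the variable ε_n(δ) converges in probability to a finite constant ε(δ). The function ε is convex and depends only on b and d. As δ ↓ 0,*

$$\varepsilon(\delta)\sim\frac{b^2\beta}{3\kappa^2\alpha^3}\,\delta^3 .$$

In particular, all three problems have asymptotic essential uniqueness for every d ≥ 1. We make no claim for d < 1 or for Euclidean instances.

For b = d = 1 the law of X is logistic [1], so α = 1/2, β = 1/3 and ε(δ) ∼ 8δ³/(9κ²).

*Numerical remark, not used in the proofs.* A rough integration of (2) gives κ ≈ 1.29. For b = d = 1, Proposition 6 then says that adding λ to each optimal edge changes a proportion about 0.79√λ of the optimum. This agrees with the values 0.112 and 0.156 tabulated in [4] for λ = 0.02 and 0.04. Our amplitude, about 0.53, differs from the fitted value 2.3 in [4]. The values of ε tabulated there exceed λδ, which is impossible for a penalised optimum in our normalisation.

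### Method

The key idea comes from [3]: charge every changed edge a nonnegative *excess*, and use the continuity of the edge lengths to turn this into a power law. For spanning trees, a cost arises from two nearly tied edges, and the result is a square. With the excess defined in Section 3, exchanging the two borderline edges at a vertex is free. A cost arises only when a third edge is nearly tied with them, and the result is a cube.

We apply this to the penalised recursion of [4], using Aldous's construction of optimal configurations from messages on a tree [1]. Sections 2–5 work on the tree. Section 6 returns to finite graphs.

Throughout, primes on random variables denote independent copies. The constants c, C > 0 depend only on b, d and the law of X, unless stated otherwise.

## 2. The penalised recursion

Let λ ≥ 0. Given a random triple (X, X⁺, X⁻), put

$$U=\lambda+X-X^+,\qquad V=X^--X.$$

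Attach independent copies of the triple to the points ξ_i. Relabel them so that the values Y_i = ξ_i − X_i increase. Define

$$\begin{aligned}
\hat X&=Y_b,\\
\hat X^+&={\min}^{(b)}\{Y_i+U_i\ (i<b),\quad Y_i-V_i\ (i\ge b)\},\\
\hat X^-&={\min}^{(b)}\{Y_i+U_i\ (i\le b),\quad Y_i-V_i\ (i> b)\}.
\end{aligned}\tag{3}$$

Define Û and V̂ from the new triple in the same way as U and V.

**Proposition 2.** *Equation (1) has a solution X with the following property. For every λ ≥ 0 it extends to a triple whose law is invariant under (3) and which satisfies X⁺ ≤ X⁻. Each moment of the triple is bounded uniformly in λ.*

The inequality X⁺ ≤ X⁻ says that U + V ≥ λ. For λ = 0 we take U = V = 0.

For a real random variable A, put G_A(y) = E(y+A)₊^d. If this is finite, the points ξ_i − A_i form a Poisson process with mean G_A(y) on (−∞,y]. Let ζ_j(A) be its j-th smallest point.

**Lemma 3.** *Suppose that G_A is finite and that A is stochastically dominated by ζ_{2b}(A). Define y₀ by G_A(y₀) = 1. Suppose that*

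$$\mathbb P\big(A\ge \min(y_0,0)-s_0\big)\ge c_0$$

*for some s₀ ≥ 0 and c₀ > 0. Then each moment of ζ_j(A), for j ≤ 2b+1, is bounded in terms of b, d, s₀ and c₀ only.*

*Proof.* If P(A ≥ −s) ≥ c, then G_A(s+t) ≥ ct^d for t ≥ 0. Hence A and the ζ_j(A) exceed s+t with probability at most C exp(−ct^d/2).

Suppose y₀ < 0. Taking s = s₀ − y₀ gives E(y₀+A)₊^{2d} ≤ C. Since E(y₀+A)₊^d = 1, Cauchy–Schwarz gives P(A > −y₀) ≥ 1/C.

So P(A ≥ −s₀) is bounded below whatever the sign of y₀. Taking s = s₀ bounds the upper tails. The lower tails follow from P(ζ₁(A) ≤ −t) ≤ E(A−t)₊^d. ∎

We will also use the estimate

$$\mathbb E\,\#\{i:\xi_i>K,\ \xi_i-A_i\le y\}\le K^{-d}\,\mathbb E(y+A)_+^{2d}.\tag{4}$$

For a family of laws with bounded moments, it shows that only boundedly many ξ_i affect (1) or (3), outside an event of uniformly small probability. Ties among the Y_i have probability zero. Hence both recursions are weakly continuous on such families.

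*Proof of Proposition 2.* **The variable X.** By the Schauder–Tychonoff theorem, the map A ↦ min(θ, ζ_b(A)) has a fixed point among the laws on [−θ,θ]. This fixed point satisfies P(A ≥ min(y₀,0)) ≥ e^{−1}. Lemma 3 bounds its moments uniformly in θ. A subsequential limit as θ → ∞ solves (1), and we fix this solution.

We record some properties of X. We have G(y) ∼ y^d as y → ∞, and P(X > y) = P(Poi(G(y)) < b). Thus X is unbounded above, G and g are positive, and X has the positive density gφ_b. The function g is nondecreasing and grows at most polynomially. Also P(X > t) = exp(−(1+o(1))t^d), so Hölder's inequality gives

$$\mathbb P(X\le -t)\le G(-t),\qquad G(-t)+g(-t)\le e^{-(1-o(1))t^d}\quad(t\to\infty).\tag{5}$$

In particular α and β are finite and positive.

For any triple with first coordinate X, the points (Y_i, U_i, V_i) form a Poisson process with intensity E[ρ(y+X); (U,V) ∈ ·] dy. By the Mecke formula,

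$$\mathbb E\,\psi(Y_b,U_b,V_b)=\int\varphi_b(y)\,\mathbb E\big[\rho(y+X)\psi(y,U,V)\big]\,dy.\tag{6}$$

**The triple.** Consider the laws with first marginal X and −θ ≤ X⁺ ≤ X⁻ ≤ θ. They form a compact convex set. For such a law, Y_i + U_i ≥ Y_i − V_i = ξ_i − X_i⁻, and therefore

$$-\theta\le\zeta_b(X^-)\le\hat X^+\le\hat X^-\le\zeta_{2b}(X^-).$$

So (3), followed by truncation of X̂⁺ and X̂⁻ at θ, maps this set continuously into itself. Take a fixed point.

We check the last hypothesis of Lemma 3 for A = X⁻, with constants independent of θ and λ. Choose s₀ ≥ 0 with P(X < −s₀) ≤ 1/4. Since U + V ≥ 0, one of two cases holds.

If P(V ≥ 0) ≥ 1/2, then P(X⁻ ≥ −s₀) ≥ 1/4, as required.

Otherwise P(U ≥ 0, X ≥ −s₀) ≥ 1/4. Since ρ ≥ 1 on [1,∞), formula (6) gives

$$\mathbb P\big(Y_b\in[s_0+1,s_0+2],\ U_b\ge0\big)\ge c.$$

Given the first b points, the others form a restriction of the original Poisson process. With conditional probability at least e^{−1}, they all satisfy Y_i − V_i > y₀. On these events X̂⁻ ≥ min(y₀,0), as required.

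Lemma 3 now bounds the moments of X⁺ and X⁻ uniformly in θ and λ. Let θ → ∞ along a subsequence. ∎

## 3. An excess identity on the tree

Let T be the Poisson weighted infinite tree, with root o. The edges from each vertex to its children have lengths given by an independent copy of (ξ_i).

Fix λ. By Kolmogorov's extension theorem, we can mark each vertex with a triple so that (3) holds at every vertex. The marked subtrees of the root's children are independent copies of the marked tree, independent of the lengths at o.

Regard the triple at v as a message from v to its parent. Define the messages directed away from the root successively: the message v→w is obtained by applying (3) to the messages that v receives from its neighbours other than w.

By the Mecke formula, E Σ_{v∼o} Ψ(o,v) can be computed as follows. Join the roots of two independent marked trees by an edge of length t, take the expectation of Ψ, and integrate against ρ(t)dt. We call this the *edge measure*. Under it, the two messages on the distinguished edge are independent copies of the triple. The edge measure is symmetric, so

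$$\mathbb E\sum_{v\sim o}\Psi(o,v)=\mathbb E\sum_{v\sim o}\Psi(v,o).\tag{7}$$

An *edge function* z is a symmetric measurable function of the marked tree seen from an edge. Write ⟨z⟩ = E Σ_{v∼o} z(ov). Call z a *fractional b-factor* if 0 ≤ z ≤ 1 and Σ_{v∼o} z(ov) = b almost surely.

Define

$$M=\{uv:\ \ell(uv)<X_{u\to v}+X_{v\to u}\},\qquad \ell_\lambda=\ell+\lambda 1_M .$$

The edges of M at v are the b edges with the smallest values of ℓ(uv) − X_{u→v}.

Let X^λ_{u→v} be X⁺_{u→v} if uv ∈ M, and X⁻_{u→v} otherwise. Put Z_v(u) = ℓ_λ(uv) − X^λ_{u→v}. The last two lines of (3) say exactly that

$$X^\lambda_{v\to w}={\min_{u\ne w}}^{(b)}Z_v(u).$$

Almost surely the values Z_v(u) at a vertex are distinct. Let a_v < A_v be the b-th and (b+1)-st smallest. It follows that

$$M_\lambda=\{uv:\ \ell_\lambda(uv)<X^\lambda_{u\to v}+X^\lambda_{v\to u}\}$$

consists, at each v, of the b edges with the smallest Z_v(u). The message X^λ_{v→w} equals A_v on these edges and a_v on the others.

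Define the potential and the *excess* by

$$\pi_\lambda(v)=\tfrac12(a_v+A_v),\qquad r_v^\lambda(u)=\operatorname{dist}\big(Z_v(u),[a_v,A_v]\big).$$

The variable π_λ(o) lies between ζ₁(X⁻) and ζ_{2b+1}(X⁻), so all its moments are finite. The first coordinates of the messages define the corresponding objects for λ = 0 on the same tree, with M₀ = M.

**Lemma 4.** *We have*

$$\langle\ell_\lambda 1_{M_\lambda}\rangle=2b\,\mathbb E\pi_\lambda(o)-\big\langle(\pi_\lambda(u)+\pi_\lambda(v)-\ell_\lambda(uv))_+\big\rangle<\infty.\tag{8}$$

*For every fractional b-factor z,*

$$\langle\ell_\lambda z\rangle-\langle\ell_\lambda1_{M_\lambda}\rangle=\mathbb E\sum_{v\sim o}r_o^\lambda(v)\,\big|z(ov)-1_{M_\lambda}(ov)\big|\ \ge 0.\tag{9}$$

*Proof.* On M_λ we have r_v^λ(u) = a_v + A_u − ℓ_λ(uv). Off M_λ we have r_v^λ(u) = ℓ_λ(uv) − a_u − A_v. Hence

$$\ell_\lambda(uv)-\pi_\lambda(u)-\pi_\lambda(v)=\mp\tfrac12\big(r_v^\lambda(u)+r_u^\lambda(v)\big),$$

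with the minus sign on M_λ and the plus sign off it. By (7), ⟨(π_λ(u)+π_λ(v))z⟩ = 2b Eπ_λ(o) for every fractional b-factor z. Taking z = 1_{M_λ} gives (8). Subtracting and using (7) again gives (9). ∎

Put

$$L(\lambda)=\langle\ell 1_{M_\lambda}\rangle,\qquad \Delta(\lambda)=\langle1_{M_\lambda\setminus M}\rangle=\langle 1_{M\setminus M_\lambda}\rangle .$$

Apply (9) with parameter λ and z = 1_M, and then with parameter 0 and z = 1_{M_λ}. Adding the two identities gives

$$\lambda\Delta(\lambda)=\mathbb ER,\qquad R=\sum_{v:\ ov\in M\triangle M_\lambda}\big(r_o^0(v)+r_o^\lambda(v)\big).\tag{10}$$

Computing the two expressions for Δ with the edge measure gives

$$\Delta(\lambda)=\mathbb E\int_0^{(V+V')_+}\rho(X+X'+s)\,ds=\mathbb E\int_0^{(U+U'-\lambda)_+}\rho(X+X'-s)\,ds.\tag{11}$$

## 4. The perturbation has size √λ

In this section and the next, 0 < λ ≤ 1 and η = √λ. We write ‖·‖ for the L^{5/4} norm.

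**Proposition 5.** *As λ ↓ 0, we have Δ(λ) + ‖U‖ + ‖V‖ = O(η), and*

$$\mathbb P\big(\hat U=\lambda+V_b,\ \hat V=U_b\big)\to1.\tag{12}$$

*Proof.* **Step 1: a cubic inequality.** Number the neighbours of o by increasing Y_i. Their penalised values are Z_i = Y_i + U_i for i ≤ b, and Z_i = Y_i − V_i for i > b. We claim that

$$R\ge\min\big(Y_{b+2}-Y_{b+1},\ Z_b-Z_{b+2}\big).$$

We may assume Z_{b+2} < Z_b. If edge b+2 belongs to M_λ, its original excess is Y_{b+2} − Y_{b+1}. If it does not, then A_o ≤ Z_{b+2} < Z_b. In that case edge b belongs to M∖M_λ, and its penalised excess is at least Z_b − Z_{b+2}. This proves the claim.

On y₁ < y₂ < y₃, the joint law of (Y_b, Y_{b+1}, Y_{b+2}) and the triples of points b and b+2 has density

$$\frac{G(y_1)^{b-1}}{(b-1)!}\,e^{-G(y_3)}\,\rho(y_1+X)\,g(y_2)\,\rho(y_3+X')$$

with respect to Lebesgue measure and the law of two independent triples. Put

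$$S=(U+V')_+,\qquad s=\min(S,1),\qquad \tau=\max(0,-X,-X').$$

Restrict to the region

$$y_1\in[\tau+1,\tau+2],\qquad y_2-y_1\in[0,s/4],\qquad y_3-y_1\in[s/2,3s/4].$$

This region has volume s²/16, and the claim gives R ≥ s/4 on it. The density there is at least ce^{−G(τ+3)} ≥ c exp(−1.2τ^d). By (10),

$$\mathbb E\big[e^{-1.2\tau^d}s^3\big]\le C\lambda\Delta(\lambda).\tag{13}$$

Now S ≤ s(1+S) and 4/5 = 1/3 + 5/12 + 1/20. By Hölder's inequality,

$$\|S\|\le\big\|e^{-0.4\tau^d}s\big\|_3\,\big\|e^{0.4\tau^d}\big\|_{12/5}\,\|1+S\|_{20}.$$

The second factor is finite by (5), since 0.4 · 12/5 < 1. The third is bounded by Proposition 2. Hence ‖S‖³ ≤ CλΔ(λ).

**Step 2: a linear inequality.** Since U + V ≥ 0 and U′ + V′ ≥ 0, both V′ − V and U − U′ are at most S. By symmetry and Jensen's inequality,

$$\|U-\mathbb EU\|\le2\|S\|,\qquad\|V-\mathbb EV\|\le2\|S\|,\qquad 0\le \mathbb EU+\mathbb EV\le\|S\|.$$

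At least one of EU and EV is therefore at most ‖S‖. The integrands in (11) are bounded by variables with bounded moments of all orders. So Hölder's inequality gives

$$\Delta(\lambda)\le C\min\big(\|U_+\|,\|V_+\|\big)\le C\|S\|.$$

Together with Step 1, this yields ‖S‖ ≤ Cη and Δ(λ) ≤ Cη.

**Step 3: centring.** Put μ = EV, which is bounded. We have shown that ‖V − μ‖ + ‖U + μ‖ ≤ Cη.

Consider any fixed number of children, taken in order of edge length. Their entries in the two lists in (3) are Y_i − μ + O_P(η). The law of the Y_i does not depend on λ and has no ties. By (4), applied to X and X⁻, the remaining children can be ignored with probability close to one.

Thus, with probability tending to one, the b-th smallest entry of each list has index b. This is (12).

The same reasoning gives U_b = −μ + O_P(η). On the other hand, V̂ has the law of V, so V̂ = μ + O_P(η). Hence (12) forces μ = O(η). ∎

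## 5. The scaling limit

**Proposition 6.** *As λ ↓ 0, we have Δ(λ) ∼ κ α^{3/2} β^{−1/2} √λ.*

*Proof.* By Proposition 5, every sequence λ → 0 has a subsequence along which (X, U/η, V/η) converges in law to some (X, Ū, V̄). It suffices to prove the assertion along such a subsequence. For smooth compactly supported f, write f_η(x) = f(x/η).

**Step 1: independence from X.** Put h(x) = E[f(Ū) | X = x] and k(x) = E[f(V̄) | X = x]. Let χ be continuous with compact support. Invariance under (3) and (12) give

$$\mathbb E\,\chi(X)f_\eta(U)=\mathbb E\,\chi(Y_b)f_\eta(V_b)+o(1),$$

and likewise with U and V exchanged. Apply (6) and pass to the limit. Since X has density gφ_b, for almost every y we obtain

$$g(y)h(y)=\mathbb E[\rho(y+X)k(X)],\qquad g(y)k(y)=\mathbb E[\rho(y+X)h(X)].$$

Both E[g(X)h(X)²] and E[g(X)k(X)²] therefore equal E[ρ(X+X′)h(X)k(X′)]. It follows that

$$\mathbb E\big[\rho(X+X')\,(h(X)-k(X'))^2\big]=0.$$

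So h(x) = k(y) for almost all (x,y) with x + y > 0. This forces h and k to equal the same constant almost everywhere.

Consequently Ū and V̄ have the same law, and each is independent of X. Let W have this law. Fatou's lemma gives E|W| < ∞. Applied to (13), it also gives E(W+W′)₊³ < ∞, and hence

$$\mathbb E W_+^3<\infty.\tag{14}$$

**Step 2: an equation for W.** We have ∫ g(y)φ_b(y)ρ(y+x)dy = g(x). So (6) gives E g(Y_b)f_η(U_b) = E g(X)f_η(U), and likewise for V. By invariance under (3),

$$\mathbb E\,g(X)\big[f_\eta(U)-f_\eta(U-\lambda)\big]+\mathbb E\,g(Y_b)D=0,\tag{15}$$

where

$$D=f_\eta(\hat U-\lambda)+f_\eta(\hat V)-f_\eta(V_b)-f_\eta(U_b).$$

Since λ/η = η and E g(X) = α, the first term of (15) is η(α E f′(W) + o(1)).

For the second term, put t_i = |Y_i − Y_b|. By (3):

- Û − λ is the b-th largest of t_i − U_i (i < b), V_b, and V_i − t_i (i > b);
- V̂ is the b-th smallest of U_i − t_i (i < b), U_b, and t_i − V_i (i > b).

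For i > b define

$$D_i=f_\eta\big(V_b\vee(V_i-t_i)\big)+f_\eta\big(U_b\wedge(t_i-V_i)\big)-f_\eta(V_b)-f_\eta(U_b).$$

For i < b use the same formula with U and V exchanged.

Let f be supported in (−K,K), and put B = |U| + |V| + Kη. Call an index i ≠ b *active* if t_i < B_i, and let Q be the number of active indices. An inactive index has D_i = 0. Its entries in the two lists lie outside (−Kη,Kη), and can be replaced by infinities of the same sign without changing D. So D = Σ_{i≠b} D_i when Q ≤ 1. In general,

$$\Big|D-\sum_{i\ne b}D_i\Big|\le C_f\,Q(Q-1).$$

The mean number of Poisson points that are active relative to a location y is

$$\mathbb E\int_{-B}^{B}\rho(y+t+X)\,dt\le C_f\,\eta\,(1+|y|)^{d-1},$$

by Hölder's inequality and Proposition 5. The Mecke formula and (5) now give

$$\mathbb E\,g(Y_b)Q(Q-1)\le C_f\,\eta^2\int g(y)^2\,\mathbb P\big(\mathrm{Poi}(G(y))<b\big)(1+|y|)^{2d-2}\,dy=O(\eta^2).$$

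Another application of the Mecke formula, with t_i = ηs, gives

$$\frac1\eta\,\mathbb E\,g(Y_b)\sum_{i>b}D_i=\mathbb E\int_{\mathbb R}\int_0^\infty g(y)\varphi_b(y)\,\rho(y+X)\,\rho(y+\eta s+X')\,\Theta(s)\,ds\,dy,$$

where

$$\Theta(s)=f\Big(\tfrac V\eta\vee\big(\tfrac{V'}\eta-s\big)\Big)+f\Big(\tfrac U\eta\wedge\big(s-\tfrac{V'}\eta\big)\Big)-f\big(\tfrac V\eta\big)-f\big(\tfrac U\eta\big).$$

The function Θ is bounded and vanishes for s > B′/η. So the double integral is bounded by B′/η times a variable with bounded moments of all orders. It is therefore uniformly integrable, and we may pass to the limit using a Skorokhod representation.

Each term of Θ involves at most one of U and V from each copy. By Step 1, the limit is (∫g³φ_b) Λf, where

$$\Lambda f=\mathbb E\int_0^\infty\Big[f\big(W\vee(W'-s)\big)+f\big(W\wedge(s-W')\big)-2f(W)\Big]ds.$$

The sum over i < b is treated identically, with φ_{b−1} in place of φ_b and y − ηs in place of y + ηs. Dividing (15) by η, we obtain

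$$\alpha\,\mathbb Ef'(W)+\beta\,\Lambda f=0.\tag{16}$$

**Step 3: solving the equation.** Write W = (α/β)^{1/2}W₀. Then W₀ satisfies (16) with α = β = 1. Put

$$p(w)=\mathbb P(W_0>w),\quad q(w)=p(-w),\quad H(w)=\mathbb E(W_0-w)_+,\quad J(w)=H(-w).$$

By Fubini's theorem, the equation becomes

$$\mathbb Ef'(W_0)+\int f'(w)\big[(1-p)H-pJ\big](w)\,dw=0.$$

Hence P(W₀ ∈ dw) + [(1−p)H − pJ]dw is a constant multiple of Lebesgue measure. By (14), the functions H, pJ and HJ tend to zero at +∞. So the constant is zero. It follows that p is continuous, then that p is continuously differentiable, and that

$$H'=-p,\qquad J'=q,\qquad p'=H-(H+J)p,\qquad q'=-J+(H+J)q.$$

These equations give (pq)′ = qH − pJ = (HJ)′. Letting w → ∞ shows that pq = HJ.

If H(w) = 0 for some w, then p(w) = 0. The pair (H,p) solves a homogeneous linear system with continuous coefficient H+J, so H would vanish identically. This is impossible. Thus H, J, p and q are positive.

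Put u = p/H = J/q. Direct differentiation gives (2). We have H(0) = J(0) and p(0) = q(0), so u(0) = 1. Also J(w)/w → 1. This proves the existence assertion for (2).

For uniqueness, note first that a solution is determined by H(0). Suppose that two solutions have H̃(0) > H(0). Then ũ < u just to the right of zero. As long as ũ < u, the ratios H̃/H and J̃/J increase. At a first w > 0 with ũ(w) = u(w), we would have

$$\tilde u'-u'=-u(\tilde H+\tilde J-H-J)<0.$$

This is impossible, since ũ − u reaches zero from below. So J̃/J ≥ H̃(0)/H(0) > 1 everywhere, contradicting the condition at infinity.

We conclude that

$$\mathbb E(W_0+W_0')_+=\int_{\mathbb R}pq=\int_{\mathbb R}HJ=\kappa.$$

**Step 4: the limit of Δ.** Use the first formula in (11), with uniform integrability as in Step 2 and independence from Step 1. This gives

$$\Delta(\lambda)/\eta\longrightarrow\mathbb E\rho(X+X')\cdot\mathbb E(W+W')_+=\alpha\,(\alpha/\beta)^{1/2}\kappa.\qquad∎$$

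## 6. Finite graphs

### 6.1 Removing the messages

Put Φ(λ) = λΔ(λ) − L(λ) + L(0), so that

$$\langle\ell_\lambda1_{M_\lambda}\rangle=L(0)+\lambda b-\Phi(\lambda).$$

By (9), L(λ) ≥ L(0). Hence Φ(λ) ≤ λΔ(λ).

Let z_λ = E[1_{M_λ} | T] and π̄_λ = E[π_λ | T], where T carries only the edge lengths. These are also the conditional expectations under the edge measure. By its symmetry, z_λ is a fractional b-factor, and π̄_λ is given by the same rule at both ends of an edge.

Apply (9) with z = z₀. Since ⟨ℓ_λ z₀⟩ = L(0) + λ⟨z₀²⟩, we get

$$\langle z_0(1-z_0)\rangle\le\Phi(\lambda)/\lambda\le\Delta(\lambda).$$

Letting λ → 0 shows that z₀ = 1_M. So M is a function of the lengths.

Now apply (9) with z = z_ν, for any ν ≥ 0. Since ⟨ℓ_λ z_ν⟩ = L(ν) + λ(b − Δ(ν)), we get

$$\Phi(\lambda)\ge\Phi(\nu)+(\lambda-\nu)\Delta(\nu).$$

Thus Φ is convex, Δ is nondecreasing, and Proposition 6 gives

$$\Phi(\lambda)=\int_0^\lambda\Delta\ \sim\ \tfrac23\,\kappa\,\alpha^{3/2}\beta^{-1/2}\lambda^{3/2}\qquad(\lambda\downarrow0).\tag{17}$$

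Finally, by Jensen's inequality, the right side of (8) does not decrease when π_λ is replaced by π̄_λ.

### 6.2 Local rules and the lower bound

The *k-neighbourhood* of a vertex is the union of the paths from it with at most k edges, each of length at most k. For an edge, take the union of the neighbourhoods of its ends.

Let z_λ^k be the conditional expectation of z_λ given the k-neighbourhood, set to zero on edges longer than k. Let π_λ^k be the conditional expectation of π̄_λ given the k-neighbourhood, truncated to [−k/2,k/2].

By martingale convergence, ⟨(1+ℓ)|z_λ^k − z_λ|⟩ → 0, and π_λ^k(o) → π̄_λ(o) in every L^q with q < ∞.

The right side of (8), evaluated with π_λ^k and ℓ + λz₀^k, converges to its value for π̄_λ. To see this, weight the edge measure by (1+ℓ)^{−d−1}. The weighted measure is finite and symmetric, and its root marginal has a square-integrable density. So the potentials at both ends converge in every L^q for this measure. Now use Hölder's inequality and 1_{ℓ≤x} ≤ (1+|x|)^{d+1}(1+ℓ)^{−d−1}.

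We realise the finite instance as

$$\omega_e=\min\big(\omega_e^{(1)}/(1-\sigma),\ \omega_e^{(2)}/\sigma\big),$$

where the two families are independent Exp(1) variables. The sequence σ = σ_n → 0 will be chosen later; it does not affect the law of the instance. Put

$$\ell^{(1)}=(n\omega^{(1)})^{1/d},\qquad \ell^{(2)}=(n\omega^{(2)}/\sigma)^{1/d},\qquad \langle z\rangle_n=\frac2N\sum_e z(e).$$

Then ℓ = min((1−σ)^{−1/d}ℓ^{(1)}, ℓ^{(2)}).

Apply the local rules to the lengths ℓ^{(1)}, using the value zero where the neighbourhood is not a tree. For fixed k, the neighbourhoods of two vertices converge in total variation to those of the roots of two independent copies of T. This is the standard exploration coupling [14, §2], which applies equally to K_{n,n}. Hence vertex averages of local functions converge in probability, provided the functions are bounded by a polynomial in the number of incident edges of length at most k.

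Let k = k(n) → ∞ slowly, with k^{dk+1} ≤ n^{1/10}. By diagonalisation we obtain functions z_λ^n and π_λ^n of ℓ^{(1)} such that, for every rational λ ≥ 0, in probability,

$$\frac1N\sum_v\Big|\sum_{e\ni v}z^n_\lambda(e)-b\Big|\to0,\qquad\langle\ell^{(1)}z_\lambda^n\rangle_n\to L(\lambda),\qquad\langle z_0^nz_\lambda^n\rangle_n\to b-\Delta(\lambda).\tag{18}$$

Moreover, N^{−1}Σ_v|π_λ^n(v)|^{d+1} = O_P(1), and

$$\frac{2b}N\sum_v\pi^n_\lambda(v)-\big\langle(\pi_\lambda^n(u)+\pi_\lambda^n(v)-\ell^{(1)}-\lambda z_0^n)_+\big\rangle_n\ge L(0)+\lambda b-\Phi(\lambda)-o_P(1).$$

Replacing ℓ^{(1)} by ℓ lowers the left side by at most ⟨(π_λ^n(u)+π_λ^n(v)−ℓ^{(2)})₊⟩_n. The conditional mean of this quantity, given ℓ^{(1)}, is O_P(σ).

After this replacement, the left side is a lower bound for ⟨(ℓ+λz₀^n)1_F⟩_n whenever F has degree b at every vertex. Thus, uniformly over all feasible F,

$$\langle\ell1_F\rangle_n+\lambda\langle z_0^n1_F\rangle_n\ge L(0)+\lambda b-\Phi(\lambda)-o_P(1).\tag{19}$$

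### 6.3 Rounding and completion

A *partial solution* is a matching if b = 1, and a union of vertex-disjoint paths if b = 2.

**Lemma 7.** *Let z be a fixed convex combination of two of the functions z_λ^n. There is a partial solution F₀, independent of ω^{(2)}, with bN/2 − o_P(n) edges, such that*

$$\langle\ell^{(1)}1_{F_0}\rangle_n\le\langle\ell^{(1)}z\rangle_n+o_P(1),\qquad\langle z_0^n1_{F_0}\rangle_n=\langle z_0^nz\rangle_n+o_P(1).$$

*Proof.* Work in the graph of edges with ℓ^{(1)} ≤ k. Its expected number of cycles with at most k edges is at most k^{dk+1}. So every family of vertex-disjoint cycles in it has o_P(n) members.

Decrease z until all its vertex sums are at most b. By (18), the total change is o_P(n). Consider the polytope of functions x with values in [0,1], vertex sums at most b, and the same values as z of the three sums Σx, Σℓ^{(1)}x and Σz₀^n x.

Take an extreme point x, and let Γ be the graph of edges with 0 < x < 1. Call a vertex of Γ *tight* if its x-sum is b. By extremality, the number of edges of Γ is at most three more than the number of tight vertices. A tight vertex has degree at least two in Γ, and

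$$\sum_{v\text{ tight}}(\deg_\Gamma v-2)+\sum_{v\text{ not tight}}\deg_\Gamma v\le6.$$

Delete the O(1) edges of Γ at vertices that are not tight or have degree at least three. What remains is a union of disjoint paths and cycles, along which consecutive values of x sum to one. Delete o_P(n) more edges so that only paths with at most √n edges remain.

Independently on each path, keep the odd-numbered edges with probability equal to their common x-value. Otherwise keep the even-numbered edges. Also keep all edges with x = 1.

A vertex of Γ has at most b−1 edges with x = 1 and gains at most one more. So all degrees are at most b. Each undeleted edge is kept with probability x, and the three sums have variance O(k²n^{3/2}) = o(n²). If b = 2, finish by deleting one edge from each cycle. ∎

To complete F₀ we use a theorem of Frankston, Kahn, Narayanan and Park [7, Theorem 1.7]. Let 𝓗 be a family of sets of size at most m, with repetitions allowed. Call it *γ-spread* if a uniformly chosen member contains any given s-element set with probability at most γ^{−s}. The theorem states that, for independent uniform [0,1] weights on the elements, the minimum weight of a member has expectation at most Cm/γ, with C universal.

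**Lemma 8.** *Let F₀ be a deterministic partial solution with bN/2 − o(n) edges. There is a feasible F with |F△F₀| = o(n) and Σ_{e∈F∖F₀} ω_e^{(2)} = o_P(1).*

*Proof.* We construct a random completion that changes O(j) = o(n) edges and whose set of new edges is cj√h-spread, where h → ∞. The quoted theorem then gives a completion whose new edges have total uniform weight O_P(h^{−1/2}). The same bound holds for exponential weights, because −log(1−x) ≤ 2x on [0,1/2].

We use the fact that a uniform permutation of j objects takes s prescribed values with probability at most (j−s)!/j! ≤ (e/j)^s.

*Matchings.* Let u₁,…,u_j and v₁,…,v_j be the unmatched vertices. Choose j disjoint groups of h edges of F₀, with h → ∞. Write each edge of F₀ as xy in a fixed order. In K_{n,n}, take the u's and x's on the same side.

Delete a uniformly chosen edge x_i y_i from each group. Join the y_i to the u's, and the x_i to the v's, by two independent uniform bijections. Prescribing s new edges prescribes at least s/2 of the deleted edges and s values of the bijections. This has probability at most h^{−s/2}(e/j)^s.

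*Tours.* Count isolated vertices as paths. Then F₀ has j₀ = o(n) paths. Choose h → ∞ with j₀h = o(n). Cut each path into blocks of 4h+2 vertices and at most one shorter block. If the number of blocks is odd, split one more.

There are now 2j blocks, where j ∼ n/(8h), and all but o(j) have full length. Choose j full blocks as *hosts*. Call the other j blocks pieces of type D.

In a host v₀…v_{4h+1}, delete two edges v_{2i−1}v_{2i}. Choose the first index uniformly in {1,…,h} and the second uniformly in {h+1,…,2h}. Call the three resulting pieces A, B and C, in order. Orient A and C from the end of the host towards the cut. Give B and D fixed orientations.

Join all pieces, head to tail, in a uniformly chosen cyclic order with pattern ADBCADBC…. This gives a tour. Each of its 4j new edges joins an end of an original block to an endpoint of one of the random cuts.

The candidate cut edges are vertex-disjoint and avoid the ends of the blocks. So prescribing s new edges prescribes at least s/2 cuts and s successor relations between pieces.

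Three of the four successor bijections are independent and uniform. Given these three, the fourth corresponds to a uniform j-cycle, which contains s′ prescribed arcs with probability at most (2e/j)^{s′}. The total probability is therefore at most h^{−s/2}(2e/j)^s. ∎

Apply Lemma 8 conditionally on the partial solution of Lemma 7. Since d ≥ 1, we have ℓ ≤ ℓ^{(2)} ≤ 1 + nω^{(2)}/σ. If σ_n → 0 slowly enough, the new edges have total length o_P(n). One choice of σ_n works for any finite number of functions z.

By (18), for rational λ₁, λ₂ ≥ 0 and weights t₁, t₂ ≥ 0 with t₁ + t₂ = 1, we obtain a feasible F with

$$\langle\ell1_F\rangle_n\le\sum_it_iL(\lambda_i)+o_P(1),\qquad\langle z_0^n1_F\rangle_n=b-\sum_it_i\Delta(\lambda_i)+o_P(1).\tag{20}$$

### 6.4 Proof of Theorem 1

**The optimum.** Taking all penalties to be zero in (19) and (20) gives ⟨ℓ1_{F*}⟩_n → L(0). For each rational λ > 0, (19) then gives

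$$\langle z_0^n1_{F^*}\rangle_n\ge b-\Delta(\lambda)-o_P(1).$$

Since ⟨z₀^n⟩_n → b and Δ(λ) → 0 as λ → 0, it follows that ⟨|1_{F*} − z₀^n|⟩_n → 0 in probability.

For a feasible F, put dist(F) = |F∖F*|/|F*| and cost(F) = (ℓ(F) − ℓ(F*))/|F*|. Uniformly in F,

$$\operatorname{dist}(F)=1-\frac{\langle z_0^n1_F\rangle_n}{b}+o_P(1),\qquad\operatorname{cost}(F)=\frac{\langle\ell1_F\rangle_n-L(0)}{b}+o_P(1).$$

**Lower bound.** Inequality (19) now reads

$$\operatorname{cost}(F)\ge\lambda\operatorname{dist}(F)-\Phi(\lambda)/b-o_P(1).\tag{21}$$

Define the convex function

$$\varepsilon(\delta)=\sup_{\lambda\ge0}\big(\lambda\delta-\Phi(\lambda)/b\big).\tag{22}$$

We first check that it is finite for δ < 1, by showing that Δ(λ) → b as λ → ∞.

Fix θ > 0. Replace ω_e by ω_e − θ^d/n when this is positive, and by a fresh exponential variable otherwise. This gives a new instance with the original law, independent of the set of edges with ℓ ≤ θ. Its optimum F contains O_P(1) such edges.

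The old lengths exceed the new ones by at most θ, so cost(F) ≤ θ + o_P(1). At most a proportion L(0)/(bθ) + o_P(1) of the edges of F* are longer than θ, so dist(F) ≥ 1 − L(0)/(bθ) − o_P(1). By (21), for rational λ,

$$\lambda\Delta(\lambda)\ge\Phi(\lambda)\ge\lambda\big(b-L(0)/\theta\big)-b\theta.$$

Letting λ → ∞ and then θ → ∞ gives Δ(λ) → b. Thus ε is finite and continuous on [0,1).

Since Φ is continuous, rational λ suffice in (22). Hence (21) gives ε_n(δ) ≥ ε(δ) − o_P(1).

**Upper bound.** Let δ < δ₁ < 1, and put λ* = sup{λ : Δ(λ) < bδ₁}. Then 0 < λ* < ∞. Choose rational numbers 0 < λ₁ < λ* < λ₂, and weights with Σt_iΔ(λ_i) = bδ₁. The solution F in (20) has dist(F) → δ₁ and

$$b\operatorname{cost}(F)\le\sum_it_i\big(\lambda_i\Delta(\lambda_i)-\Phi(\lambda_i)\big)+o_P(1).$$

As λ₁ and λ₂ approach λ*, the sum tends to bλ*δ₁ − Φ(λ*), which is at most bε(δ₁). Letting δ₁ ↓ δ gives ε_n(δ) ≤ ε(δ) + o_P(1).

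**Asymptotics.** By (17), Φ(λ)/b ∼ (2/3)aλ^{3/2}, where a = κα^{3/2}β^{−1/2}/b. Since Δ is nondecreasing and positive on (0,∞), the maximisers in (22) tend to zero with δ. Therefore

$$\varepsilon(\delta)\sim\sup_{\lambda\ge0}\Big(\lambda\delta-\tfrac23a\lambda^{3/2}\Big)=\frac{\delta^3}{3a^2}=\frac{b^2\beta}{3\kappa^2\alpha^3}\,\delta^3.\qquad∎$$
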